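\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Kb}{\overline K}
\newcommand{\Ks}{K^{s}}
\newcommand{\Nb}{\overline N}
\newcommand{\LL}{\mathbb L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}{\overline}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\newtheorem*{rem}{Remark}

\title{Vojta's inequality and effective Mordell--Lang\\ in positive characteristic}
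\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\subsubsection*{Abstract}
We deduce from the Manin--Mumford theorem an effective bound, linear in the discriminant, for the height of algebraic points on subvarieties of semi-abelian varieties over global function fields. For abelian varieties without isotrivial part we prove gcd and $abc$ inequalities. We then prove Vojta's inequality, with a constant factor in front of the discriminant and the counting function, for smooth projective varieties with a separable generically finite map to such an abelian variety.
\end{quotation}

\section*{Introduction}

Our purpose is to bound the height of points on subvarieties of semi-abelian varieties in characteristic $p$, and on varieties which cover them. Hrushovski's Mordell--Lang theorem \cite{Hru} says that few points of a finitely generated group lie on such a subvariety. It does not say how large these points can be, nor how their size depends on their field of definition. For non-isotrivial curves these questions are answered by the inequalities of Szpiro \cite{Szp} and Kim \cite{Kim}. In higher dimension the model for an answer is Vojta's conjecture \cite{Voj}. R\"ossler \cite{Ros} and Corpet \cite{Cor} derived Mordell--Lang from the Manin--Mumford theorem. We derive from it height inequalities of Vojta's type in every dimension, and an effective form of Mordell--Lang.

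\bigskip

Let $k=\ov{\mathbb F}_p$, let $K$ be the function field of a smooth projective curve $B$ over $k$, and let $\Ks\subset\Kb$ be its separable and algebraic closures. A global field $K_0$ of characteristic $p$ gives such a field $K=K_0k$. Consider the valuations $v$ of $\Kb$ which extend $\ord_b$ for some $b\in B(k)$. They carry a measure $\mu$: those above a place $w$ of a finite extension $L$, of ramification index $e_w$, have measure $e_w/[L:K]$. The height of a point of projective space is $h(x)=-\int\min_j v(x_j)\,d\mu$.

If $Z$ is a closed subscheme of a projective variety and $P\notin Z$, we have local heights $\la_v(Z,P)\geq0$ (see \cite{Sil}), and we put
\[h_Z(P)=\int\la_v\,d\mu,\qquad N^{(T)}(Z,P)=\int\min(\la_v,T)\,d\mu,\qquad \Nb(Z,P)=\mu\{v:\la_v>0\}.\]
For $L/K$ finite, let $L_s=L\cap\Ks$, and let $d(L)$ be the degree of the different of $L_s/K$ divided by $[L_s:K]$. Thus $2g(L)-2=[L_s:K]\,(2g(B)-2+d(L))$. The discriminant of a point is $d(P)=d(K(P))$. For separable $P$, the function $\Nb$ differs from Vojta's reduced counting function by at most $d(P)$.

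Let $G$ be a semi-abelian variety over $K$, with a locally closed embedding in projective space. Over some affine open set $B^\circ\subset B$ it has a model $\mc G$ which is an extension of an abelian scheme by a torus. For $P\in G(\Kb)$ let $\Sigma_P$ be the set of $v$ which lie above $B\smallsetminus B^\circ$ or at which $P$ is not an integral point of $\mc G$, and set
\[\delta(P)=1+d(P)+\mu(\Sigma_P).\]
When $G$ is abelian, $\delta(P)-d(P)$ is constant. A \emph{coset} is a translate of a semi-abelian subvariety. An abelian variety is \emph{traceless} if, over $\Kb$, no non-zero abelian subvariety of it is isogenous to one defined over $k$.

\begin{defi}
Let $F\supset k$ be algebraically closed. An irreducible closed subvariety $Y$ of a semi-abelian variety $G$ over $F$ is \emph{special} if it is the inverse image of $y+\varphi(Y_0)\subset G/C$, where
\begin{itemize}
\item $C\subset G$ is a reduced algebraic subgroup and $y\in (G/C)(F)$;
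\item $Y_0$ is an irreducible closed subvariety of a semi-abelian variety $G_0$, both defined over $k$;
\item $\varphi:G_{0,F}\to G/C$ is a homomorphism with finite kernel.
\end{itemize}
For a closed subset $X\subset G_{\Kb}$, we write $Z(X)$ for the Zariski closure of the union of the special subvarieties of positive dimension contained in $X$.
\end{defi}

In a traceless abelian variety, the special subvarieties are the cosets. The only deep diophantine result that we use is the following one.

\begin{thm}[Manin--Mumford; Pink--R\"ossler \cite{PR}, Scanlon \cite{ScaMM}]\label{MM}
An irreducible closed subvariety of a semi-abelian variety over an algebraically closed field of characteristic $p$ is special if its torsion points are Zariski dense in it.
\end{thm}

Our first result concerns all algebraic points, separable or not.

\begin{thm}\label{A}
Let $G$ be a semi-abelian variety over $K$ and $X\subset G_{\Kb}$ a closed subset. There is a constant $c$ such that
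\[h(P)\leq c\,\delta(P)\qquad\text{for all }P\in X(\Kb)\smallsetminus Z(X).\]
No smaller closed set than $Z(X)$ has this property. Given equations for $G$, $X$ and a closed set $Z\supset Z(X)$, one can compute a constant $c$ which is valid outside $Z$.
\end{thm}

\begin{cor}\label{algo}
Let $K_0$ be a global field of characteristic $p$.

$i)$ Given $G$, $X$, $Z$ as above over $K_0$ and a finite set $S$ of places, the finitely many $S$-integral points of $G(K_0)$ which lie in $X\smallsetminus Z$ can be computed.

$ii)$ Given a closed subvariety $X$ of a traceless abelian variety over $K_0$, one can compute finitely many cosets contained in $X$ whose union contains $X(K_0)$.
\end{cor}

These algorithms need neither generators of a Mordell--Weil group nor the finiteness of a Tate--Shafarevich group. The next two theorems go beyond closed subvarieties.

\begin{thm}\label{B}
Let $A$ be a traceless abelian variety over $K$, let $Z\subsetneq A$ be a closed subscheme, and let $\eps>0$.

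$i)$ There are constants $T$ and $c$ such that, for all $P\in A(\Ks)\smallsetminus Z$,
\[h_Z(P)\leq N^{(T)}(Z,P)+\eps h(P)+c\,(1+d(P)).\]

$ii)$ If $Z$ has codimension at least $2$, there is a constant $c$ such that, for all $P\in A(\Ks)$ outside a proper closed subset,
\[h_Z(P)\leq \eps h(P)+c\,(1+d(P)).\]
\end{thm}

\begin{thm}\label{C}
Let $X$ be a smooth projective geometrically connected variety over $K$. Let $f:X\to A$ be a morphism to a traceless abelian variety which is generically finite and separable onto its image. Let $D$ be an effective divisor on $X$ and let $\eps>0$. There is a constant $c$ such that, for all $x\in X(\Ks)$ outside a proper closed subset,
\[h_{K_X+D}(x)\leq\eps h(x)+c\,\bigl(1+d(x)+\Nb(D,x)\bigr).\]
\end{thm}

Let us see at once what this gives for the conjectures of Lang and Vojta.

\begin{cor}\label{LV}
Keep the notation of Theorem \ref{C}.

$i)$ If $D_0$ is an ample effective divisor on $A$, there is a constant $c$ such that $h(P)\leq c(1+d(P)+\Nb(D_0,P))$ for all $P\in A(\Ks)\smallsetminus D_0$. In particular, over a global field, $A\smallsetminus D_0$ has finitely many $S$-integral points.

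$ii)$ If $S\subset B(k)$ is finite, there is a constant $c$ such that
\[\int_{v\mid S}\la_v(D,x)\,d\mu+h_{K_X}(x)\leq\eps h(x)+c\,(1+d(x))\]
for $x\in X(\Ks)$ outside a proper closed subset. For rational points this is exactly Vojta's main conjecture for $(X,D)$.

$iii)$ If $K_X+D$ is big, there is a constant $c$ such that $h(x)\leq c(1+d(x)+\Nb(D,x))$ for $x\in X(\Ks)$ outside a proper closed subset.
\end{cor}

\begin{proof}
For $i)$, use Theorem \ref{B}\,$i)$ and $N^{(T)}\leq T\Nb$. For $ii)$, add Theorem \ref{C} for the zero divisor to Theorem \ref{B}\,$i)$ for $f(D)$, noting that the valuations above $S$ have finite measure. For $iii)$, write a multiple of $K_X+D$ as an ample divisor plus an effective one.
\end{proof}

\begin{note}
In characteristic $p$, effective forms of Mordell--Lang were known for curves \cite{Szp}, for tori (Derksen and Masser \cite{DM}) and for groups defined over a finite field (Bell, Ghioca and Moosa \cite{BGM}). Part $i)$ of Corollary \ref{LV} contains the analogue of a theorem of Faltings \cite{Fal}. Voloch \cite{Vol} proved that analogue under a further genericity hypothesis on $A$. Related approximation results and bounds on multiplicities are due to Hrushovski \cite{Hru}, Scanlon \cite{Scaabc} and Wisson \cite{Wis}. In characteristic $0$, the closest results are Moriwaki's inequality for varieties with ample cotangent bundle \cite{Mor}, Buium's $abc$ theorem \cite{Bui}, the work of Xie and Yuan \cite{XY} and of Gao \cite{Gao1} on ramified covers, and Gao's gcd and $abc$ inequalities for rational points \cite{Gao2}.
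\end{note}

Section 1 gives the basic estimates. The main one writes any point as $a+p^nQ$, where $a$ has bounded height and $Q$ is separable with controlled discriminant. This takes the place of the finiteness of $\Gamma/p^n\Gamma$, on which proofs of Mordell--Lang have relied since Abramovich and Voloch \cite{AV}. Section 2 shows that highly $p$-divisible subvarieties are special, uniformly in families. Theorem \ref{A} and its corollary follow in Section 3. Section 4 proves Theorem \ref{B}, and Section 5 proves Theorem \ref{C}.

\section{Heights and discriminants}

This section gives tools for lowering the dimension of a variety through a given point while controlling its height. We fix $t\in K\smallsetminus K^p$. It is a $p$-basis of every separable algebraic extension of $K$, and we write $\partial=d/dt$. For $x\in\Kb$ we put $h(x)=h(1:x)$. For an infinite separable extension $L$, we let $d(L)$ be the supremum of $d$ over the finite subextensions.

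\subsection{Differentiation}

\begin{lem}\label{der}
Let $L/K$ be finite and separable, and let $x\in L^\times$. The constants $c$ and $c_n$ below do not depend on $L$ or $x$.

$i)$ The valuations ramified in $L/K$ have measure at most $2d(L)$. Those with $v(x)\neq0$ have measure at most $2h(x)+d(L)$.

$ii)$ We have $h(\partial x)\leq 2h(x)+d(L)+c$.

$iii)$ There is a function $\gamma_L\geq0$, with $\int\gamma_L\,d\mu\leq d(L)+c$, such that if $x=\sum_{j<p^n}t^jx_j$ with $x_j\in L^{p^n}$, then $v(x_j)\geq v(x)-c_n(1+\gamma_L(v))$ for all $v$.

$iv)$ We have $d(LL')\leq d(L)+d(L')$ for $L'/K$ finite separable. If $\alpha$ is separable of degree $r$ over $L$, then $d(L(\alpha))\leq d(L)+(2r-2)h(\alpha)$.
\end{lem}

\begin{proof}
Part $i)$ follows from $\sum_w(e_w-1)\leq[L:K]\,d(L)$, since $x$ has at most $2[L:K]h(x)$ zeros and poles.

For $v$ above $w$, put $\gamma_L(v)=\max(0,\ord_w dt)/e_w+|v(t)|$. The divisor of $dt$ on $L$ is the pull-back of its divisor on $K$ plus the different, which bounds $\int\gamma_L$. If $\pi$ is a uniformizer at $w$, then $\partial x=(dx/d\pi)/(dt/d\pi)$. Hence
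\[v(\partial x)\geq 2\min(v(x),0)-\gamma_L(v),\qquad v(\partial x)\geq v(x)-1-\gamma_L(v).\]
The first inequality gives $ii)$. The second gives $iii)$ for $n=1$, because the $x_j$ are then $\mathbb F_p[t]$-linear combinations of $x,\partial x,\dots,\partial^{p-1}x$. For larger $n$, repeat the argument on the $x_j^{1/p}$.

In $iv)$, the different of $LL'/L$ divides that of $L'/K$, since local rings of integers are monogenic. Finally, at each place the discriminant of $L(\alpha)/L$ divides that of the primitive minimal polynomial of $\alpha$, which has degree $2r-2$ in the coefficients.
\end{proof}

\subsection{Subvarieties of bounded size}

We say that a closed subset $Y\subset G_{\Kb}$ has \emph{size at most} $(\Delta,\rho)$ if it is the zero locus in $G$ of forms of degree $\Delta$ whose coefficients have height at most $\rho$. If this holds for some $\rho$, we say that $Y$ has \emph{complexity at most} $\Delta$. We say that an irreducible $Y$ is \emph{defined over} a field if its reduced structure over $\Kb$ descends to that field.

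\begin{lem}\label{size}
For all $\Delta$ and $n$ there are computable constants $\Delta'$ and $c$ with the following properties. Let $Y$ have size at most $(\Delta,\rho)$.

$i)$ Each irreducible component $Y'$ of $Y$ is cut out in $G$, as a scheme, by the forms of degree $\Delta'$ vanishing on it. The reduced echelon basis of this space of forms has coefficients of height at most $c(\rho+1)$. If $Y'=\{P\}$, then $h(P)\leq c(\rho+1)$.

$ii)$ The image and the inverse image of $Y$ under $[p^n]$, and its translate by a point of height at most $\rho$, have size at most $(\Delta',c(\rho+1))$.
\end{lem}

\begin{proof}
The bounds on degrees belong to classical elimination theory \cite{Sei}. The pairs formed by the given coefficients and the required ones make up a computable constructible set, with finite fibres over the given coefficients. Each required coefficient is therefore a root of a non-zero polynomial, taken from a finite list, whose coefficients are polynomials in the given ones. This bounds its height.
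\end{proof}

We call the basis in $i)$ the \emph{echelon basis} of $Y'$. Its coefficients generate the field of definition of $Y'$. A \emph{constructible family} of subvarieties will mean a set of irreducible subvarieties whose echelon bases, in one fixed degree, form a constructible set over $\Kb$.

The next lemma differentiates the equations of a variety, as Derksen and Masser \cite{DM} do for linear equations.

\begin{lem}\label{cut}
For every $\Delta$ there are computable constants $\Delta'$ and $c$ with the following property. Let $L/K$ be separable algebraic with $d(L)<\infty$, let $Y$ have size at most $(\Delta,\rho)$, and let $Q\in Y\cap G(L)$. Then there is an irreducible $W$ defined over $L$, with $Q\in W\subset Y$, of size at most $(\Delta',c(\rho+d(L)+1))$.
\end{lem}

\begin{proof}
We argue by induction on the dimension. By Lemma \ref{size} we may take $Y$ irreducible, and we may suppose that it is not defined over $L$. If some $\sigma\in\mathrm{Aut}(\Kb/L)$ moves $Y$, we replace $Y$ by $Y\cap\sigma Y$.

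Otherwise the coefficients of the echelon basis lie in $L^{1/p^e}$, for a minimal $e\geq1$. The derivation $\partial_e x=(\partial(x^{p^e}))^{1/p^e}$ of this field has kernel $L^{1/p^{e-1}}\supset L$. By Lemma \ref{der} it satisfies $h(\partial_ex)\leq2h(x)+d(L)+c$, with $c$ independent of $e$. Apply it to the coefficients of the echelon basis. The resulting forms vanish at $Q$, and at least one of them is non-zero. That form involves no pivot monomial, so it does not vanish on $Y$. We intersect $Y$ with its zero locus.
\end{proof}

\subsection{Division points}

Our theorems are unaffected by a finite separable extension of $K$ or a change of projective embedding. We may therefore assume that the toric part of $G$ is split, and that $G[\ell]\subset G(K)$ for a fixed prime $\ell\neq p$. We embed $G$ through its usual compactification, by a multiple of the boundary divisor plus the pull-back of a symmetric ample class from the abelian quotient. Then $[\ell]^*$ multiplies these two classes by $\ell$ and $\ell^2$, so
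\begin{equation}\label{ell}
h(\ell x)\geq\ell h(x)-c_0\qquad(x\in G(\Kb))
\end{equation}
with a computable $c_0\geq 0$. We write $[p^n]=V^n\circ\mathrm{Fr}^n$, where $\mathrm{Fr}^n:G\to G^{(p^n)}$ raises the coordinates to the power $p^n$.

\begin{lem}\label{div}
For every $P\in G(\Kb)$ there is a separable algebraic extension $L/K$, containing $K(P)\cap\Ks$, with $d(L)\leq\delta(P)$, such that for every $n$ one can write
\[P=a+p^nQ,\qquad h(a)\leq c_0+1,\qquad Q\in G(L).\]
\end{lem}

\begin{proof}
Write $K(P)=L_0^{1/p^e}$ with $L_0/K$ separable. Adjoin to $K(P)$ all the points $a$ such that $\ell^ma=P$ for some $m$. Since $G[\ell]$ is rational, we get a Galois pro-$\ell$ extension, unramified outside $\Sigma_P$. It has the form $L^{1/p^e}$, where $L/L_0$ is Galois with the same inertia groups. These have order prime to $p$, so the ramification is tame and $d(L)\leq d(L_0)+\mu(\Sigma_P)$.

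Take $m$ large with $\ell^m=1+up^{n+e}$, $u\in\Z$, and take $a$ with $\ell^ma=P$. By \eqref{ell} we have $h(a)\leq c_0+1$. The point $Q=up^ea=uV^e(\mathrm{Fr}^ea)$ lies in $G(L)$, and $P=a+p^nQ$.
\end{proof}

\section{Highly divisible subvarieties}

We now prove the geometric statement on which the rest depends. It can also be extracted from Hrushovski's model-theoretic proof of Mordell--Lang. We deduce it from Theorem \ref{MM}, using the lifting maps of \cite{Ros} and \cite{Cor}. The extra work consists in specializing a whole family to one formal disc over $k$.

\begin{thm}\label{unif}
Let $\mc C$ be a constructible family of subvarieties of $G_{\Kb}$, none of which is special. Then there is an integer $n$ such that no member of $\mc C$ is of the form $p^nW$, with $W$ irreducible and defined over $\Ks$. Such an $n$ can be computed from $\mc C$.
\end{thm}

\begin{proof}
We may assume that $\mc C$ is defined over $K$ as a constructible set, that $t$ is an \'etale coordinate on $B^\circ$, and that the embedding of $G$ extends to $\mc G$. Suppose that for each $i$ there is a member $p^iW^{(i)}$, with $W^{(i)}$ defined over $\Ks$. For fixed $N$, the varieties $p^{i-N}W^{(i)}$ have bounded complexity. Let $\Omega$ be a non-principal ultrapower of $\Ks$. It is separably closed, with $p$-basis $t$. Taking ultraproducts, we get geometrically integral subvarieties $W_N\subset G_\Omega$ such that $pW_{N+1}=W_N$, and such that $Y=W_0$ is a member of $\mc C$ over $\Omega$.

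Write the echelon basis of $Y$ as $f_\alpha=m_\alpha-\sum_{\beta=1}^rc_{\alpha\beta}m'_\beta$, where $m'_1,\dots,m'_r$ are the non-pivot monomials. Let $\Lambda=k[B^\circ][c_{\alpha\beta}][1/u]\subset\Omega$, and let $\mc Y\subset\mc G_\Lambda$ be defined by the $f_\alpha$. We choose $u\ne0$ in $k[B^\circ][c_{\alpha\beta}]$ so that
\begin{itemize}
\item $\mc Y$ is flat over $\Lambda$, with geometrically integral fibres on which the $m'_\beta$ are linearly independent;
\item every fibre lying above the generic point of $B$ belongs to $\mc C$.
\end{itemize}
Extend a $k$-homomorphism $\Lambda\to k$ to a place of $\ov\Omega$, with valuation ring $\mc O$ and residue field $k$. Let $\bar G$ and $\bar Y$ be the special fibres of $\mc G_{\mc O}$ and $\mc Y_{\mc O}$. We will use the fact that, on a flat $\mc O$-scheme of finite type, every $k$-point of the special fibre lifts to an $\mc O$-point.

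\medskip
\noindent\emph{Step 1: lifting maps.} Since $t$ is a $p$-basis, there is a homomorphism $\theta:\Omega\to\Omega[[\tau]]$ with $\theta(x)\equiv x\bmod\tau$ and $\theta(t)=t+\tau$. It maps $k[B^\circ]$ into $k[B^\circ][[\tau]]$. Let $\mc G^\theta$ be the pull-back of $\mc G$ by $\theta$. For a $k[B^\circ]$-algebra $R$, define
\[\rho_N:\mc G(R)\to\mc G^\theta\bigl(R[\tau]/\tau^{p^N}\bigr),\qquad w\mapsto p^N\tilde w,\]
where $\tilde w$ is any lift of $w$. This does not depend on the lift, because $\mathrm{Fr}^N$ kills the points which vanish modulo $\tau$. So $\rho_N$ is a homomorphism, functorial in $R$.

If $w\in W_N(\Omega)$, then $\theta(w)$ is a lift of $w$. Hence $\rho_N(w)$ is the truncation of $\theta(p^Nw)$, and it is a zero of the forms $\theta(f_\alpha)$. This is a closed condition on $w$, and $W_N(\Omega)$ is dense in $W_N$. Therefore
\begin{equation}\label{lift}
\theta(f_\alpha)(\rho_N(w))\equiv0\bmod\tau^{p^N}\qquad\text{for all }w\in W_N(\ov\Omega).
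\end{equation}

\medskip
\noindent\emph{Step 2: specialization.} Choose $y_1,\dots,y_r\in\bar Y(k)$ with $\det(m'_\beta(y_j))\neq0$. Lift them to $\mc Y(\mc O)$, and write the lifts as $p^Nw_j$ with $w_j\in W_N(\ov\Omega)$. The $w_j$ are $\mc O$-points, since $[p^N]$ is finite on $\mc G$. For $w=w_1,\dots,w_r$, the congruences \eqref{lift} form a linear system for the $\theta(c_{\alpha\beta})$. Its coefficients lie in $\mc O[\tau]/\tau^{p^N}$ and its determinant is a unit. As $N$ is arbitrary, $\theta(c_{\alpha\beta})\in\mc O[[\tau]]$, and so $\theta(\Lambda)\subset\mc O[[\tau]]$.

Reduction now gives a homomorphism $\iota:\Lambda\to k[[\tau]]$. It is injective on $k[B^\circ]$, because $\iota(t)$ is not constant. Let $\mc Y_\iota\subset\mc G_\iota$ be the pull-backs by $\iota$. The generic fibre $Y_\iota$ of $\mc Y_\iota$ is a member of $\mc C$ over $k((\tau))$.

The reductions of the $\mc O$-points of $W_N$ form a closed subset $\bar W_N\subset\bar G$. We have $\bar W_0=\bar Y$ and $p\bar W_{N+1}=\bar W_N$. Choose irreducible closed sets $U_N\subset\bar W_N$ with $U_0=\bar Y$ and $pU_{N+1}=U_N$. Each $U_N$ is a component of $[p^N]^{-1}\bar Y$. The $\rho_N$ define a homomorphism
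\[\rho:\varprojlim_{[p]}\bar G(k)\longrightarrow\mc G_\iota(k[[\tau]]),\]
such that $\rho(\xi)$ lifts $\xi_0$. By \eqref{lift}, it maps $U_\infty=\varprojlim U_N(k)$ into $\mc Y_\iota$. Every point of $\bar Y(k)$ is some $\xi_0$ with $\xi\in U_\infty$. Comparing dimensions, we see that the points $\rho(\xi)$, for $\xi\in U_\infty$ with $\xi_0$ smooth on $\bar Y$, are dense in $Y_\iota$.

\medskip
\noindent\emph{Step 3: torsion points.} Fix $\eta\in U_\infty$ with $\eta_0$ smooth on $\bar Y$. Put $U'_N=U_N-\eta_N$, $U'_\infty=U_\infty-\eta$ and $Y'=Y_\iota-\rho(\eta)$. The map $[p^N]$ is the composite of a universal homeomorphism and an \'etale map. So only one component of $[p^N]^{-1}U'_0$ passes through any point lying above a smooth point of $U'_0$. Let $\sigma$ be the Frobenius of a finite field over which $\bar G$ and $U'_0$ are defined. Since $0\in U'_N$, we get $\sigma U'_N=U'_N$.

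Let $T_p=\varprojlim\bar G[p^N](k)$, and let $S\subset T_p$ be the set of $\zeta$ with $\zeta_N+U'_N=U'_N$ for all $N$. It is a $\sigma$-stable $\Z_p$-submodule. The group $\rho(S)$ preserves the dense subset $\rho(U'_\infty)$ of $Y'$, so it stabilizes $Y'$.

Take $\xi\in U'_\infty$ with $\xi_0$ smooth on $U'_0$, and take $m\geq1$ with $\sigma^m\xi_0=\xi_0$. Then $\zeta=\sigma^m\xi-\xi$ lies in $T_p$. The components $U'_N$ and $U'_N+\zeta_N$ both contain $\sigma^m\xi_N$, so $\zeta\in S$. Now $\sigma^m-1$ is injective on $T_p$, because $\bar G$ has finitely many points over a finite field. It is therefore bijective on $T_p\otimes\Q$ and on $S\otimes\Q$. As $\xi_0$ is torsion, a non-zero multiple of $\xi$ lies in $T_p$. Hence a non-zero multiple of $\xi$ lies in $S$.

Let $H$ be the identity component of the reduced stabilizer of $Y'$. We have shown that $\rho(\xi)$ is torsion modulo $H$. Torsion points are thus dense in $\rho(\xi)+H\subset Y'$, and therefore in $Y'$. By Theorem \ref{MM}, $Y_\iota$ is special.

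Reduced subgroups and homomorphisms of semi-abelian varieties over $\Kb$ remain the same over larger fields. So $Y_\iota=Y_1+y$, where $Y_1$ is a special subvariety of $G_{\Kb}$. The set of $y$ with $Y_1+y\in\mc C$ is constructible over $\Kb$ and non-empty, so it has a $\Kb$-point. This contradicts the hypothesis on $\mc C$.

\medskip
\noindent\emph{Step 4: computing $n$.} For given $n$, the $W$ with $p^nW\in\mc C$ form a computable constructible family. We must decide whether the corresponding constructible set has a $\Ks$-point. Split it into irreducible locally closed pieces. If the closure of a piece is defined over $\Ks$, its $\Ks$-points are dense. If not, the proof of Lemma \ref{cut} gives an explicit proper closed subset which contains all its $\Ks$-points, and we continue with this subset. The test terminates, and we apply it to $n=1,2,\dots$ in turn.
\end{proof}

\begin{cor}\label{coset}
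Let $A$ be a traceless abelian variety. For every $\Delta$ there is a computable $n$ with the following property. Any subvariety of complexity at most $\Delta$ which has the form $a+p^nW$, with $a\in A(\Kb)$ and $W$ irreducible and defined over $\Ks$, is a coset.
\end{cor}

\begin{proof}
Apply the theorem to the family of all translates of those irreducible subvarieties of complexity at most $\Delta$ which are not cosets.
\end{proof}

\section{An effective height bound}

We combine the two previous sections in a descent on the dimension.

\begin{proof}[Proof of Theorem \ref{A}]
Let $Z\supset Z(X)$ be closed, let $P\in X(\Kb)\smallsetminus Z$, and let $L$ be given by Lemma \ref{div}. We construct irreducible subvarieties $X\supset Y_0\supsetneq Y_1\supsetneq\cdots$ containing $P$. Each $Y_j$ will have size at most $(\Delta_j,C_j\delta(P))$, where $\Delta_j$ and $C_j$ are computable and independent of $P$.

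Take for $Y_0$ a component of $X$ through $P$. Suppose that $Y_j$ has been constructed and has positive dimension. Consider the irreducible subvarieties of positive dimension and complexity at most $\Delta_j$ which are contained in $X$ but not in $Z$. Let $\mc C_j$ be the constructible family of all their translates. It has no special member, so Theorem \ref{unif} provides an integer $n$.

Write $P=a+p^nQ$ as in Lemma \ref{div}. Lemma \ref{cut}, applied to $[p^n]^{-1}(Y_j-a)$, gives an irreducible $W\ni Q$ defined over $L$. Put
\[Y_{j+1}=a+p^nW\subset Y_j.\]
This variety contains $P$, and Lemmas \ref{size} and \ref{cut} bound its size as required. We have $Y_j-a\in\mc C_j$ and $p^nW\notin\mc C_j$, so $Y_{j+1}\neq Y_j$. After at most $\dim X$ steps we reach $\{P\}$, and Lemma \ref{size} gives $h(P)\leq c\,\delta(P)$ with $c$ computable.

It remains to show that $Z(X)$ is minimal. Let $Y\subset X$ be special of positive dimension, and let $Z'$ be a closed set which does not contain $Y$. It is enough to find infinitely many points of $Y\smallsetminus Z'$ which are defined over one global field and are integral outside one finite set of places. Indeed $\delta$ is bounded on such points, and by Northcott's theorem $h$ is not.

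Let $C$, $G_0$, $Y_0$, $\varphi$ be as in the definition of a special subvariety. If $\dim C>0$, take $y\in Y\smallsetminus Z'$ and a non-torsion point $z\in C(\Kb)$. Infinitely many of the points $y+nz$ avoid $Z'$, because $0$ lies in the closure of $\{nz:n\geq n_0\}$ for every $n_0$.

If $C$ is finite, choose an isogeny $G/C\to G$ whose composite with the projection is some $[m]$. Composing it with $\varphi$ gives $\psi:G_0\to G$ with finite kernel, and $Y=y+\psi(Y')$ for a point $y$ and a component $Y'$ of $[m]^{-1}Y_0$. Choose a curve in $Y'$, defined over a finite field with Frobenius $\Phi$, whose image in $Y$ is not contained in $Z'$. If $z$ is a non-constant $\Kb$-point of this curve, almost all the points $y+\psi(\Phi^nz)$ avoid $Z'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{algo}]
In both parts $\delta$ has a computable bound on the points considered. So $i)$ follows by listing the points of bounded height.

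For $ii)$, run the same construction with Corollary \ref{coset} in place of the families $\mc C_j$. It stops at a coset $P+H\subset X$ whose size has a computable bound. The abelian subvarieties $H$ of bounded complexity form a constructible family, which is finite by rigidity. We can therefore list them and find a global field $K_1\supset K_0$ over which they are all defined. The echelon basis of $P+H$ has its coefficients in $K_1$, and their heights are bounded. We list all such bases and keep those which define a coset contained in $X$.
\end{proof}

\section{An approximation theorem}

Theorem \ref{B} will be proved by contradiction, starting from a sequence of points whose discriminants are small compared with their heights. It is convenient to view such a sequence as one point over an ultraproduct.

\subsection{Small elements}

Fix a non-principal ultrafilter $\mc U$ on $\mathbb N$ and real numbers $s_i\to\infty$. For a real sequence $r=(r_i)$, put $\|r\|=\lim_{\mc U}r_i/s_i$. The \emph{mass} of a sequence $\phi=(\phi_i)$ of functions of $v$ is $\|\phi\|=\|(\int\phi_i\,d\mu)\|$. The mass of a sequence of sets is that of their indicator functions. We usually drop the index $i$. Inside the ultrapower of $\Ks$, define
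\[\LL=\{x:\|d(K(x))\|=0\},\qquad E=\{x\in\LL:\|h(x)\|=0\}.\]
By Lemma \ref{der}\,$iv)$ these are fields containing $\Ks$, and $E$ is separably closed. They do not change if $K$ is replaced by a finite separable extension. The field $E$ is algebraically closed in $\LL$. By Lemma \ref{der}\,$ii)$ it is stable under $\partial$, so $t$ is a $p$-basis of both fields. It follows that $\LL/E$ is a regular extension.

Call a function \emph{negligible} if it is bounded by a finite sum of functions $|v(x)|$ with $x\in E^\times$. By Lemma \ref{der}\,$i)$, it then has mass zero and vanishes outside a set of mass zero. Let $Z$ be a closed subscheme of a projective variety over $E$, defined by finitely many forms $f$. For an $\LL$-point $Q\notin Z$ put
\[\la_v(Z,Q)=\min_f\bigl(v(f(Q))-v(Q)\deg f-v(f)\bigr),\]
where the valuation of a tuple or a form is the least valuation of its entries. The usual rules for inclusions, products and pull-backs of ideals \cite{Sil} come from polynomial identities over $E$. So they hold up to negligible functions.

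When $\|h(Q)\|<\infty$, we measure the contribution of large multiplicities by
\[\nu(Z,Q)=\lim_{T\to\infty}\bigl\|\max(\la(Z,Q)-T,\,0)\bigr\|\ \leq\ \|\la(Z,Q)\|.\]
It is unchanged if we add to $\la$ a bounded function or a function of mass zero. It is monotone in $Z$ and subadditive for products of ideals. Hence the condition $\nu(Z,Q)>0$ depends only on the support of $Z$, and it passes to some irreducible component. We also note that
\begin{equation}\label{supp}
\text{if $\nu(Z,Q)=0$ and $\{\la(Z,Q)>0\}$ has mass zero, then $\|\la(Z,Q)\|=0$.}
\end{equation}

\begin{lem}\label{flat}
Let $Z$ be a closed subscheme of projective space over $E$, and let $Z^\flat$ be its largest closed subscheme defined over $E^{p^n}$. If $Q\notin Z$ has coordinates in $\LL^{p^n}$, then $\nu(Z^\flat,Q)=\nu(Z,Q)$.
\end{lem}

\begin{proof}
Write each defining form as $f=\sum_{j<p^n}t^jf_j$, with $f_j$ over $E^{p^n}$. The $f_j$ define $Z^\flat$. The values $f_j(Q)$ lie in $\LL^{p^n}$, so Lemma \ref{der}\,$iii)$ gives $v(f_j(Q))\geq v(f(Q))-c_n(1+\gamma(v))$, where $\gamma$ has mass zero.
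\end{proof}

\begin{lem}\label{locus}
Let $A$ be a traceless abelian variety over $\Ks$ and let $P\in A(\LL)$.

$i)$ There are $a\in A(E)$ and $Q_n\in A(\LL)$ such that $P=a+Q_0$ and $Q_n=pQ_{n+1}$ for all $n\geq0$.

$ii)$ The Zariski closure of $P$ over $E$ is $b+H$, where $b\in A(E)$ and $H$ is an abelian subvariety defined over $\Ks$.
\end{lem}

\begin{proof}
For $i)$, apply Lemma \ref{div} to $P_i$ with $n=i$. For $ii)$, the closure $W_n$ of $Q_n$ over $E$ is geometrically integral, since $\LL/E$ is regular. The closure of $P$ is $a+p^nW_n$ for every $n$. Corollary \ref{coset} carries over to the ultrapower, so this closure is a coset. It has an $E$-point because $E$ is separably closed.
\end{proof}

\subsection{Generic points}

In this subsection $A$ is a traceless abelian variety of dimension $g$, embedded by a symmetric very ample bundle $\mc L$. We take a point $P\in A(\LL)$ which is generic over $E$ and has $\|h(P)\|<\infty$. The points $Q_n$ of Lemma \ref{locus} are then generic too. The N\'eron--Tate height shows that $\|h(Q_n)\|=p^{-2n}\|h(P)\|$.

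The first proposition uses an auxiliary section, in the manner of the gcd estimates of Corvaja and Zannier \cite{CZ}. The gain comes from taking its coefficients to be $p^n$-th powers.

\begin{prop}\label{gcd}
If $Z\subset A_E$ has codimension at least $2$, the set $\{\la(Z,P)>0\}$ has mass zero.
\end{prop}

\begin{proof}
We may assume that $g\geq2$ and that $Z$ is the proper intersection of two hypersurface sections of degree $\Delta$. Let $n$ be large and even, and put
\[A'=A^{(p^n)},\quad \mc L'=\mc L^{(p^n)},\quad Q'=\mathrm{Fr}^nQ_n,\quad Z'=(V^n)^{-1}(Z-a).\]
Then $\|h(Q')\|=p^{-n}\|h(P)\|$, and $\la(Z',Q')=\la(Z,P)$ up to a negligible function. The bundle $(V^n)^*\mc L$ is numerically equivalent to $\mc L'^{p^n}$, as one sees by pulling back by $\mathrm{Fr}^n$. So $Z'$ is the proper intersection of two divisors numerically equivalent to $\mc L'^m$, with $m=p^n\Delta$.

Put $M=g\Delta p^{3n/2}>2m$ and $\chi=\chi(\mc L)$. The Koszul resolution and the vanishing theorem for ample bundles on abelian varieties give
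\[h^0(Z',\mc L'^M)=\chi\cdot\bigl(M^g-2(M-m)^g+(M-2m)^g\bigr)\leq\chi\, g(g-1)m^2M^{g-2}.\]
Hence $p^nh^0(Z',\mc L'^M)<\chi M^g=h^0(A',\mc L'^M)$. The pair $(A',\mc L')$ is defined over $E^{p^n}$, and $[E:E^{p^n}]=p^n$. So there is a non-zero section $s$ of $\mc L'^M$, \emph{defined over $E^{p^n}$}, which vanishes on $Z'$. As $n$ is large, it is given by a form of degree $M$. It does not vanish at the generic point $Q'$.

The coefficients of $s$ and the coordinates of $Q'$ are $p^n$-th powers in $\LL$. By Lemma \ref{der}\,$i)$, outside a set of mass zero $\la_v(\dv s,Q')$ is an integer multiple of $p^n$. Outside a further set of mass zero it is at least $\la_v(Z,P)$. By the product formula its mass is $M\|h(Q')\|$. The mass of $\{\la(Z,P)>0\}$ is therefore at most
\[p^{-n}M\|h(Q')\|=g\Delta\,p^{-n/2}\|h(P)\|,\]
which tends to $0$ as $n\to\infty$.
\end{proof}

The second proposition is reduced to the case $Z=\{0\}$. There we exploit the scarcity of separable $p$-power torsion, an idea due to Voloch \cite{Vol}. We use it in a scheme-theoretic form which applies to every traceless abelian variety.

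\begin{prop}\label{mult}
For every closed subscheme $Z\subsetneq A_E$ we have $\nu(Z,P)=0$.
\end{prop}

\begin{proof}
Suppose not, and take an irreducible $Z$ of least dimension with $\nu(Z,P)>0$.

\medskip
\noindent\emph{Step 1: reduction to the origin.} For each $n$, some component $W$ of $[p^n]^{-1}(Z-a)$ has $\nu(W,Q_n)>0$. By minimality of $Z$, no proper closed subset of $W$ has this property.

We claim that the reduced structure of $W$ over $\ov E$ is defined over $E$. It is defined over some $E^{1/p^e}$. Its image $W'$ under $\mathrm{Fr}^e$ is then defined over $E$, and $\nu(W',\mathrm{Fr}^eQ_n)>0$. If the claim were false, $W'$ would not be defined over $E^{p^e}$. The subscheme $W'^\flat$, taken relative to $E^{p^e}$, would have smaller dimension. By Lemma \ref{flat}, its inverse image in $W$ would contradict minimality.

Corollary \ref{coset} now shows that $Z$ is a coset $b+H$, with $b\in A(E)$ and $H\neq A$. Replacing $A$ by $A/H$ and $P$ by the image of $P-b$, we may assume that $Z=\{0\}$ and $g\geq1$. In this situation the claim says that $W$ is a point $b_n\in A(E)$. Replacing $Q_n$ by $Q_n-b_n$, we have $P=p^nQ_n$.

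\medskip
\noindent\emph{Step 2: a bound for $\nu$.} Let $S_n=(\ker V^n)^\flat\subset A^{(p^n)}$, taken relative to $E^{p^n}$. The equations in the proof of Lemma \ref{flat} show that $S_n$ is defined over $(\Ks)^{p^n}$. So is the schematic image of $S_n\times S_n$ under subtraction, which therefore lies in $S_n$ by maximality. Thus $S_n$ is a subgroup scheme. The quotient $A_n=A^{(p^n)}/S_n$ has a model over $(\Ks)^{p^n}$, and $V^n$ induces an isogeny $u_n:A_n\to A$. Let $e_n$ be its degree.

Let $R_n\in A_n(\LL)$ be the image of $\mathrm{Fr}^nQ_n$, so that $u_n(R_n)=P$. By Lemma \ref{flat},
\[\nu(0,P)=\nu(S_n,\mathrm{Fr}^nQ_n)\leq\|\la(0,R_n)\|.\]
Put $r=\lfloor e_n^{1/g}\rfloor$. Since $h^0(u_n^*\mc L)=e_n\chi(\mc L)>r^g$, some non-zero section of $u_n^*\mc L$ vanishes to order at least $r$ at the origin. It does not vanish at the generic point $R_n$, so $r\|\la(0,R_n)\|\leq\|h(P)\|$. It is thus enough to show that the $e_n$ are unbounded.

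\medskip
\noindent\emph{Step 3: the degrees are unbounded.} The Verschiebung $A^{(p^{n+1})}\to A^{(p^n)}$ is defined over $(\Ks)^{p^n}$. By maximality it maps $S_{n+1}$ into $S_n$, so $u_{n+1}$ factors through $u_n$. If the $e_n$ were bounded, all the $A_n$ with $n$ large would be isomorphic to one abelian variety $A_*$. This variety would have a model over each $(\Ks)^{p^n}$.

Choose a polarization of $A_*$ and a level structure of order at least $3$ and prime to $p$. They descend to each of these models, because the fields $(\Ks)^{p^n}$ are separably closed. The corresponding point of the fine moduli scheme has coordinates in $\bigcap_n(\Ks)^{p^n}=k$. So $A_*$ is defined over $k$, which is impossible since $A$ is traceless.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $i)$ fails. Then there are points $P_i\in A(\Ks)\smallsetminus Z$ with
\[\int\max(\la_v(Z,P_i)-i,\,0)\,d\mu>\eps h(P_i)+i\,(1+d(P_i)).\]
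The left side is $O(1+h(P_i))$. With $s_i=1+h(P_i)$, we get a point $P\in A(\LL)\smallsetminus Z$ with $\|h(P)\|=1$ and $\nu(Z,P)\geq\eps$. By Lemma \ref{locus}, $P-b$ is generic over $E$ in a traceless abelian variety $H$. This contradicts Proposition \ref{mult} for the subscheme $(Z-b)\cap H$.

Suppose that $ii)$ fails. There are countably many closed subsets of $A_{\Kb}$. In the same way we therefore get $P\in A(\LL)$, generic over $\Kb$, with $\|h(P)\|=1$ and $\|\la(Z,P)\|\geq\eps$. Its closure over $E$ is a coset $b+H=P+H$, and $H\neq0$. For $x$ outside a proper closed subset of $A_{\Kb}$, the intersection $Z\cap(x+H)$ is empty or has codimension at least $2$ in $x+H$. This holds in particular for $x=P$. Propositions \ref{gcd} and \ref{mult} and \eqref{supp} give $\|\la(Z,P)\|=0$, a contradiction.
\end{proof}

\section{Vojta's inequality}

We can now prove the last theorem. A counterexample would meet the ramification divisor of $f$ at many places. We will see that $f$ is unramified at a sufficiently general one of these places. The argument treats tame and wild ramification together.

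\begin{proof}[Proof of Theorem \ref{C}]
Suppose that the theorem fails. As before, with $s_i=1+h(x_i)$, we obtain a point $x\in X(\LL)$, generic over $\Kb$, such that
\[\|h(x)\|=1,\qquad\|\Nb(D,x)\|=0,\qquad\|h_{K_X+D}(x)\|\geq\eps.\]
Put $Y=f(X)$ and $P=f(x)$. Let $b+H$ be the closure of $P$ over $E$. Applying Lemma \ref{locus}\,$i)$ in $H$ and changing $b$, we may write $P=b+Q_0$, with $Q_n=pQ_{n+1}$ generic in $H$ over $E$. We extend $K$ so that $H$ is defined over it.

\medskip
\noindent\emph{Step 1: the ramification divisor.} If $Z\subsetneq X$ is closed, then $P\notin f(Z)$. Proposition \ref{mult}, applied in $H$, gives $\nu(Z,x)=0$. In particular $\|h_D(x)\|=0$ by \eqref{supp}, and so $\|h_{K_X}(x)\|\geq\eps$.

We have $P+H\subset Y$, and $P$ is generic in $Y$ over $\Kb$. Hence $Y$ is the inverse image of a subvariety $S\subset A/H$. Choose a smooth dense open set $S^\circ\subset S$ with trivial canonical bundle, and let $Y^\circ$ and $X^\circ$ be its inverse images. Then $Y^\circ$ is smooth with trivial canonical bundle, and $X^\circ\to Y^\circ$ is generically \'etale. Let $R$ be the closure in $X$ of the Jacobian divisor of this map. It is linearly equivalent to $K_X$ up to a divisor supported above $S\smallsetminus S^\circ$.

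The image of $x$ in $S$ is the image of $b$, which is an $E$-point of $S^\circ$. So the divisor above $S\smallsetminus S^\circ$ contributes no mass, and $\|\la(R,x)\|\geq\eps$. By \eqref{supp}, the set $\{\la(R,x)>0\}$ has positive mass. Let $D'$ be a hypersurface section of $A$ which contains $f(R)$ but not $Y$. The set $\{\la(D',P)>T\}$ has mass $O(1/T)$. So for $T$ large the set
\[\Sigma=\{v:\la_v(R,x)>0,\ \la_v(D',P)\leq T\}\]
has positive mass.

\medskip
\noindent\emph{Step 2: a general place.} Choose a countable subfield $E_0\subset E$ which contains $K$ and the coordinates of $b$, and which has $p$-basis $t$. Put
\[F_0=E_0(Q_0)=E_0(P),\qquad F=\bigcup_nE_0(Q_n),\qquad F'=F(x).\]
Since $Q_n=V(\mathrm{Fr}\,Q_{n+1})$, we have $F=E_0F^p=F^p(t)$. So $t$ is a $p$-basis of $F$. It is also a $p$-basis of $F'$, which is finite and separable over $F$.

Each of the following conditions on $v$ fails only on a set of mass zero, by Lemma \ref{der}\,$i)$ and Proposition \ref{gcd}:
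\begin{itemize}
\item $v(z)=0$, for a given $z\in E_0^\times$;
\item $v$ is unramified in $K(z)/K$, for a given $z\in F'$;
\item $\la_v(Z,Q_0)=0$, for a given closed $Z\subset H_{E_0}$ of codimension at least $2$.
\end{itemize}
There are countably many such conditions. Enumerate them, and choose $v_i\in\Sigma_i$ satisfying the first $j$ of them, with $j\leq i$ as large as possible. Since $\Sigma$ has positive mass, each condition holds for $\mc U$-almost all $i$. The $v_i$ define a valuation $v$ of $\LL$, with values in the ultrapower of $\Q$.

This valuation is trivial on $E_0$. Its centre on $(b+H)_{E_0}$ has codimension at most one and lies on $D'$. It is therefore a point of codimension one, whose local ring is the valuation ring of $v|F_0$. A local equation of $D'$ has positive value at most $T$. The second condition shows that the values on $F'$ lie in the ultrapower of $\Z$. As $F'$ is algebraic over $F_0$, these values are ordinary integers. Thus $v$ is a non-trivial discrete valuation on $F$ and on $F'$, with values in $\Z$.

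\medskip
\noindent\emph{Step 3: $F'/F$ is unramified at $v$.} Let $\Phi$ be $F$ or $F'$, and let $\kappa$ be its residue field. The fundamental inequality for the extension $\Phi/\Phi^p$ gives
\[p=[\Phi:\Phi^p]\geq p\,[\kappa:\kappa^p].\]
So $\kappa$ is perfect, and there is $s\in\Phi$ with $v(t-s^p)>0$.

Since $v$ is trivial on $K$, almost all $v_i$ lie above points of $B$ at which $t$ is an \'etale coordinate. Hence $v(t-t_0)=1$ for some $t_0$ in the ultrapower of $k$. Now
\[t-s^p=(t-t_0)+(t_0^{1/p}-s)^p.\]
The last term has positive value. Its value is at least $p$, because $v$ is unramified in $K(s)/K$. So $v(t-s^p)=1$.

Both $F$ and $F'$ therefore have value group $\Z$ and perfect residue field. The finite separable extension $F'/F$ is thus unramified at $v$.

\medskip
\noindent\emph{Step 4: conclusion.} Identify $K(S)\subset K(Y)\subset K(X)$ with subfields of $\LL$ by means of $x$. The valuation $v$ is trivial on $K(S)\subset E_0$, so its centre $\eta$ on $Y$ lies in the generic fibre of $Y\to S$. The base change of that fibre to $E_0$ is $(b+H)_{E_0}$. By Step 2, $\eta$ has codimension at most one. It lies on $f(R)$, so it has codimension exactly one in $Y^\circ$. The map $f$ is finite above $\eta$, and the centre of $v$ on $X$ is a point of $R$ above $\eta$. Hence $K(X)/K(Y)$ is not \'etale at $v$. In other words, the inertia group of $K(Y)$ at $v$ does not fix $K(X)$.

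On the other hand, $F$ is obtained from $K(Y)$ by extending the constants from $K(S)$ to $E_0$, and then passing to the tower of isogenies $[p^n]$ of $H$. The first operation is a separable extension of constants followed by a purely inseparable one. Each $[p^n]$ is the composite of an \'etale isogeny and a purely inseparable one. Separable extensions of constants and \'etale maps give formally smooth extensions of discrete valuation rings, and these induce surjections on inertia groups. Purely inseparable extensions do not change inertia groups. By compactness, the inertia group of $F$ maps onto that of $K(Y)$. By Step 3 it fixes $K(X)$, and we have a contradiction.
\end{proof}

\begin{rem}
Tracelessness cannot be dropped from Theorems \ref{B}\,$i)$ and \ref{C}. The Frobenius images of a non-constant point violate the first on a constant elliptic curve, and the second on a constant curve of genus at least $2$. Unlike Theorem \ref{A}, Theorems \ref{B} and \ref{C} are proved here only for separable points, and without computable constants. In Theorem \ref{C} the coefficient of $d$ and $\Nb$ depends on the data and on $\eps$. We do not obtain the coefficient $1$ which Vojta conjectures in characteristic $0$.
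\end{rem}

\end{document}
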